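\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}

\newcommand\R{{\mathbf R}}
\newcommand\Z{{\mathbf Z}}
\newcommand\T{{\mathbf T}}
\newcommand\Sp{{\mathbf S}}
\renewcommand\P{{\mathbf P}}
\newcommand\E{{\mathbf E}}
\newcommand\CE{{\mathcal E}}
\newcommand\CM{{\mathcal M}}
\newcommand\CN{{\mathcal N}}
\newcommand\eps{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{condition}{Condition}

\begin{document}

\title[Nodal domains of random eigenfunctions]{Nodal domains of random eigenfunctions: exponential concentration for general coefficients}
\author{Claude}
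\date{Autonomous unpublished manuscript}

\begin{abstract}
Nazarov and Sodin proved that the number of nodal domains of a gaussian spherical harmonic is exponentially concentrated. We prove the same, with the gaussian centering, for random signs and all other independent normalized subgaussian coefficients, in every orthonormal basis of every eigenspace of $\Sp^d$ or $\T^d$. For iid coefficients in the usual basis of spherical harmonics, the subgaussian hypothesis is also necessary.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\CM$ be the unit sphere $\Sp^d$ or the torus $\T^d=\R^d/\Z^d$, where $d\ge2$, with volume normalized to be one. Given an eigenvalue $\lambda^2>0$, write $\CE_\lambda$ for the space of real solutions of
$$-\Delta f=\lambda^2f,$$
and $n$ for its dimension. The nodal domains of $f\in\CE_\lambda$ are the connected components of $\{f\ne0\}$. We study their number $\CN(f)$ when $f$ is random.

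\subsection{Deterministic bounds}
On the sphere $\lambda^2=\ell(\ell+d-1)$ and $n\asymp\lambda^{d-1}$. On the torus $\lambda^2=4\pi^2m$, and $n$ is the number of $\mu\in\Z^d$ with $|\mu|^2=m$. In both cases the Faber--Krahn inequality (see \cite{BM}) shows that
\begin{equation}\label{eqn:FK}
\text{every nodal domain has volume }\gg\lambda^{-d}.
\end{equation}
Hence $\CN(f)\ll\lambda^d$. There is no corresponding lower bound, as some spherical harmonics on $\Sp^2$ of arbitrarily high degree have only two nodal domains \cite{Le}.

\subsection{The gaussian model}
Fix an orthonormal basis $\varphi_1,\dots,\varphi_n$ of $\CE_\lambda$ and independent standard gaussians $g_j$, and set
$$G=\frac1{\sqrt n}\sum_{j=1}^ng_j\varphi_j,\qquad a_\lambda=\lambda^{-d}\,\E\,\CN(G).$$
The law of $G$ does not depend on the basis. The basic result on this model is due to Nazarov and Sodin.

\begin{theorem}\cite{NS1}\label{theorem:NS}
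On $\Sp^2$ the numbers $a_\lambda$ tend to a limit $a>0$, and for every $\eps>0$ there are $C(\eps),c(\eps)>0$ such that
$$\P\big(|\lambda^{-2}\CN(G)-a|>\eps\big)\le C(\eps)e^{-c(\eps)n}.$$
\end{theorem}

The convergence of $a_\lambda$ to a positive limit $a=a(d)$ holds on every sphere \cite{NS2,SW}. Rozenshein \cite{Ro} proved exponential concentration for the gaussian model on $\T^d$. On $\T^2$ the numbers $a_\lambda$ do not converge \cite{KW}, so we will center our estimates at $a_\lambda$ itself.

\subsection{Partial results for other distributions}
Replace the $g_j$ by independent real random variables $\xi_j$ of mean zero and variance one:
\begin{equation}\label{eqn:F}
F=\frac1{\sqrt n}\sum_{j=1}^n\xi_j\varphi_j.
\end{equation}
The law of $F$ may depend on the basis, and the nodal set may be singular with positive probability.

For iid coefficients on $\Sp^2$, Sartori \cite{Sa} proved that $\E\,\CN(F)=(a+o(1))\lambda^2$. On $\T^2$, Buckley and Wigman \cite{BW}, extending work of Bourgain \cite{Bo}, obtained the gaussian asymptotics for all eigenfunctions with flat Fourier coefficients, provided that $m$ avoids an exceptional set of relative density zero. Exponential concentration beyond the gaussian case is known for zeros in one dimension. Nguyen and Zeitouni \cite{NZ} treated trigonometric polynomials, and Nguyen \cite{Ng} treated toral eigenfunctions restricted to a curve. To our knowledge, the following question has remained open.

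\begin{question}\label{question}
For which coefficient distributions is Theorem \ref{theorem:NS} true? Is it true for random signs?
\end{question}

\subsection{General coefficients and main results}
We need no hypothesis on the basis or on the eigenvalue.

{\bf Assumption on the coefficients.}
\begin{condition}\label{cond}
The $\xi_j$ are independent, with $\E\xi_j=0$, $\E\xi_j^2=1$ and $\E\exp(\xi_j^2/K^2)\le2$ for a fixed $K$.
\end{condition}

\begin{theorem}[subgaussian distributions]\label{theorem:main}
There are constants $A=A(d)>0$ and $c=c(d,K)>0$ with the following property. Let $F$ be given by \eqref{eqn:F} in any orthonormal basis of any $\CE_\lambda$, assume Condition \ref{cond}, and let $0<\eps\le1/2$. Then, with probability at least $1-2\exp(-c\eps^An)$, the inequality
$$|\lambda^{-d}\CN(f)-a_\lambda|\le\eps$$
holds for $f=F$, and simultaneously for all $f\in\CE_\lambda$ with $\|f-F\|\le\eps^A$.
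\end{theorem}

For random signs, the conclusion therefore survives even if an adversary flips $\eps^{2A}n/4$ signs after seeing them. Since $\lambda^{-d}\CN$ is bounded, integrating the tail bound for $F$ and for $G$ gives universality of every fixed moment with a power saving:
$$\E\,\CN(F)^k=\E\,\CN(G)^k+O_{K,k}(\lambda^{dk}n^{-1/A}).$$
We have not optimized $A$, which is far larger than the exponents known in the gaussian case.

The next result describes the effect of heavier tails.

\begin{theorem}[general distributions]\label{theorem:tails}
Let the $\xi_j$ be iid copies of a variable $\xi$ of mean zero and variance one, and let $0<\eps\le1/2$.
\begin{enumerate}[(i)]
\item There are $c,\delta,U>0$, depending only on $d$, $\eps$ and the law of $\xi$, such that $\E\,\xi^2\mathbf 1_{|\xi|>U}\le\delta/2$ and
$$\P\big(|\lambda^{-d}\CN(F)-a_\lambda|>\eps\big)\le2e^{-cn}+\P\Big(\sum_{j=1}^n\xi_j^2\mathbf 1_{|\xi_j|>U}>\delta n\Big).$$
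In particular, the left side tends to zero as $n\to\infty$.
\item Suppose that $\varphi_1$ is a zonal harmonic on $\Sp^d$, or a function $\sqrt2\cos(2\pi\langle\mu,x\rangle)$ on $\T^d$. There is $T=T(d,\eps)$ such that for all large $\lambda$,
$$\P\big(\CN(F)\le\eps\lambda^d\big)\ge\tfrac12\,\P\big(|\xi|>T\sqrt n\big).$$
\end{enumerate}
\end{theorem}

The two theorems answer Question \ref{question}.

\begin{corollary}\label{cor:iff}
In each eigenspace of $\Sp^d$ choose an orthonormal basis containing a zonal harmonic, for instance the usual one. Let the $\xi_j$ be iid copies of a variable $\xi$ of mean zero and variance one. The following are equivalent.
\begin{itemize}
\item For every $\eps>0$ there are $C(\eps),c(\eps)>0$ such that, for all $\lambda$,
$$\P\big(|\lambda^{-d}\CN(F)-a(d)|>\eps\big)\le C(\eps)e^{-c(\eps)n}.$$
\item $\E\exp(t\xi^2)<\infty$ for some $t>0$.
\end{itemize}
\end{corollary}

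The idea of combining concentration of measure with stability of nodal domains under small $L^2$ perturbations belongs to Nazarov and Sodin \cite{NS1}. Isoperimetry in product spaces was brought into this scheme in \cite{NZ}. Local central limit theorems based on $L^p$ bounds for eigenfunctions appear in \cite{KSW,Sa}. Our main step is to squeeze $\CN$, for \emph{every} eigenfunction, between two averages of local Lipschitz functionals of polynomial complexity. The gap between them has to be estimated only for $G$, so no small ball estimate for $F$ is required.

Section \ref{section:local} states a general theorem on such averages, together with the approximation of $\CN$. The approximation is proved in Sections \ref{section:det} and \ref{section:construction}. Section \ref{section:deloc} shows that every basis is delocalized. We deduce the results above in Section \ref{section:main}, and prove the general theorem in Section \ref{section:general}.

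{\bf Notation.} The measure $dx$ is the normalized volume, and $\|\cdot\|$ is the norm of $L^2(dx)$. Constants implied by $O$, $\ll$ and $\gg$ depend only on $d$, unless a subscript says otherwise. We set $\CN(0)=0$. By semialgebraic triviality, $\CN$ is a Borel function on $\CE_\lambda$.

\section{Supporting results: local statistics}\label{section:local}

From now on we multiply all lengths on $\CM$ by $\lambda$, keeping $dx$ a probability measure. Balls, diameters and derivatives refer to the new metric, in which $-\Delta f=f$ for $f\in\CE_\lambda$. Put
$$J(f)=(f^2+|\nabla f|^2)^{1/2}.$$

We record three standard facts. First, the measure $v(r)$ of the open ball $B(x,r)$ is independent of $x$. As the curvature is nonnegative,
\begin{equation}\label{eqn:volume}
v(r)\ge(r/s)^dv(s)\qquad(0<r\le s).
\end{equation}
Second, the rescaled manifolds have uniformly bounded geometry, so interior elliptic estimates give
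\begin{equation}\label{eqn:elliptic}
J(f)(y)+|\nabla^2f(y)|\ll\Big(\frac1{v(1)}\int_{B(y,1)}f^2\Big)^{1/2}\qquad(f\in\CE_\lambda).
\end{equation}
Third, at every point and for every unit tangent vector $e$,
\begin{equation}\label{eqn:cov}
\sum_j\varphi_j^2=n,\qquad\sum_j\varphi_j\,\partial_e\varphi_j=0,\qquad\sum_j(\partial_e\varphi_j)^2=\frac nd.
\end{equation}
Indeed, these sums do not depend on the basis, so they are invariant under isometries. The isometry group is transitive, and the stabilizer of a point acts irreducibly on the tangent space. The constants are then found by integration.

Given a radius $r$, let $H_x$ be the $L^2$ space of the uniform probability measure on $B(x,r)$, and let $\|\cdot\|_x$ be its norm. By Jensen's inequality and Fubini's theorem,
\begin{equation}\label{eqn:average}
\int\|f\|_x^q\,dx\le\int|f|^q\,dx\qquad(q\ge2).
\end{equation}
We consider functions on $\CE_\lambda$ of the form $\Psi(f)=\int\Psi_x(f)\,dx$, where $\Psi_x(f)$ is continuous in $x$ for each $f\in\CE_\lambda$.

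\begin{assumption}\label{assumption}
For some $Q\ge2$ the following hold.
\begin{enumerate}
\item ({\it Locality}) Each $\Psi_x$ is a function on $H_x$, for a common radius $1\le r\le Q$.
\item ({\it Boundedness}) $0\le\Psi_x\le Q$.
\item ({\it Lipschitz bound}) $|\Psi_x(u)-\Psi_x(w)|\le Q\|u-w\|_x$ for all $u,w\in H_x$.
\end{enumerate}
\end{assumption}

We then call $\Psi$ a \emph{local statistic of complexity $Q$}. By \eqref{eqn:average} it satisfies
\begin{equation}\label{eqn:Lip}
|\Psi(f)-\Psi(g)|\le Q\|f-g\|.
\end{equation}

\begin{theorem}[concentration of local statistics]\label{theorem:local}
Let $B=3d^2(d+2)$. There is $c=c(d,K)>0$ such that, under Condition \ref{cond}, every local statistic of complexity $Q$ satisfies
$$\P\big(|\Psi(F)-\E\Psi(G)|>1/Q\big)\le2\exp(-cQ^{-B}n).$$
\end{theorem}

\begin{theorem}[approximation of the nodal count]\label{theorem:approx}
For every $R\ge R_0(d)$ there are local statistics $\Psi^-,\Psi^+$ of complexity $R^{2d^2}$ such that
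\begin{equation}\label{eqn:squeeze}
\Psi^-(f)\le\lambda^{-d}\CN(f)\le\Psi^+(f)+O(R^{-1/2})\qquad\text{for all }f\in\CE_\lambda,
\end{equation}
and
\begin{equation}\label{eqn:gap}
\E\big(\Psi^+(G)-\Psi^-(G)\big)\ll R^{-1/2}.
\end{equation}
\end{theorem}

\section{Proof of Theorem \ref{theorem:approx}: the deterministic lemmas}\label{section:det}

We first show that long nodal domains are rare. On the torus, this slicing argument appears in \cite{Ro}.

\begin{lemma}\label{lemma:long}
For $s\ge1$, a function $f\in\CE_\lambda$ has $O(\lambda^d/s)$ nodal domains of diameter greater than $s$.
\end{lemma}

\begin{proof}
We may assume $s\ll\lambda$, since otherwise there are no such domains. Use the original coordinates $x_i$, which lie in $[-1,1]$ for the sphere and in $\R/\Z$ for the torus. On a domain of diameter greater than $s$, some coordinate varies by $\gg s/\lambda$. Being connected, the domain meets one of $O(\lambda/s)$ slices $\{x_i=t\}$ chosen in advance. Each slice is a round sphere or a torus of dimension $d-1$.

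Stereographic projection, or the substitution $u_k=\tan(\pi x_k)$, identifies a dense open subset of the slice with $\R^{d-1}$. There $f$ becomes a polynomial of degree $O(\lambda)$ divided by a positive function. The complement of the zero set of a real polynomial of degree at most $D\ge1$ in $k$ variables has $O_k(D^k)$ components \cite{Wa}. Every nodal domain meeting the slice contains one of these components. So each slice meets $O(\lambda^{d-1})$ nodal domains.
\end{proof}

Let $\CN_R(x,f)$ be the number of nodal domains of $f$ whose closure lies in $B(x,R)$, and put
$$\nu_R(x,f)=\frac{\CN_R(x,f)}{\lambda^dv(R)}.$$
By \eqref{eqn:FK} there is $C_0=C_0(d)$ with $0\le\nu_R\le C_0$. The next lemma is a version of the integral-geometric sandwich of \cite{NS1,NS2}.

\begin{lemma}\label{lemma:sandwich}
For $R\ge4$ and $f\in\CE_\lambda$,
$$0\le\lambda^{-d}\CN(f)-\int\nu_R(x,f)\,dx\ll R^{-1/2}.$$
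\end{lemma}

\begin{proof}
Let $D$ be a nodal domain and $y\in D$. The set $\{x:\overline D\subset B(x,R)\}$ is contained in $B(y,R)$. Summing over $D$ gives the first inequality. If $D$ has diameter at most $\sqrt R$, the same set contains $B(y,R-\sqrt R)$, whose measure is at least $(1-dR^{-1/2})v(R)$ by \eqref{eqn:volume}. There are $O(\lambda^d)$ such domains, and by Lemma \ref{lemma:long} there are $O(\lambda^dR^{-1/2})$ others.
\end{proof}

The last lemma is a form of the standard isotopy argument.

\begin{lemma}\label{lemma:stable}
Let $f,g\in\CE_\lambda$ and $\alpha>0$. Suppose that $J(f)\ge2\alpha$ and $J(g-f)\le\alpha$ on $B(x,R+1)$, where $R>1$. Then
$$\CN_{R-1}(x,f)\le\CN_R(x,g)\le\CN_{R+1}(x,f).$$
\end{lemma}

\begin{proof}
Put $h=g-f$ and $f_t=f+th$ for $0\le t\le1$. On $B(x,R+1)$ we have $J(f_t)\ge\alpha\ge|h|$. Hence the vector field
$$X_t=-\frac{h\,\nabla f_t}{J(f_t)^2}$$
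is smooth there and has length at most one. Along any trajectory $\gamma$, the function $u(t)=f_t(\gamma(t))$ satisfies
$$u'=h-\frac{h|\nabla f_t|^2}{J(f_t)^2}=\frac{h}{J(f_t)^2}\,u^2.$$
So $u$ either vanishes identically or never vanishes.

It follows that the flow from time $0$ to time $1$ defines a diffeomorphism $\Theta$ from $B(x,R-1)$ onto an open subset of $B(x,R)$, and that $g\circ\Theta$ vanishes exactly where $f$ does. Let $D$ be a nodal domain of $f$ with $\overline D\subset B(x,R-1)$. Then $\Theta(D)$ is open and connected, $g$ has no zero in it, and $g$ vanishes on its boundary $\Theta(\partial D)$. Thus $\Theta(D)$ is a nodal domain of $g$ with closure in $B(x,R)$. Distinct domains have distinct images, which proves the first inequality. For the second, run the flow backwards from $B(x,R)$.
\end{proof}

\section{Proof of Theorem \ref{theorem:approx}: construction of the two statistics}\label{section:construction}

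Take $r=R+3$ in the definition of $H_x$. By \eqref{eqn:volume} and \eqref{eqn:elliptic} there is $C_1=C_1(d)\ge1$ such that every $h\in\CE_\lambda$ satisfies
\begin{equation}\label{eqn:C2}
J(h)+|\nabla^2h|\le C_1R^{d/2}\|h\|_x\quad\text{on }B(x,R+2).
\end{equation}
Set
$$\alpha=R^{-1-d(d+3)/2},\qquad\tau=\frac{\alpha}{C_1R^{d/2}},\qquad L=\frac{C_0}\tau.$$
For $u\in H_x$ define the Lipschitz envelopes of the local count by
\begin{align*}
\Psi_x^-(u)&=\min\Big\{C_0,\ \inf_{g\in\CE_\lambda}\big(\nu_R(x,g)+L\|u-g\|_x\big)\Big\},\\
\Psi_x^+(u)&=\max\Big\{0,\ \sup_{g\in\CE_\lambda}\big(\nu_R(x,g)-L\|u-g\|_x\big)\Big\}.
\end{align*}

\subsection{Verification of Assumption \ref{assumption} and of \eqref{eqn:squeeze}}
Both functions are $L$-Lipschitz on $H_x$ and take values in $[0,C_0]$. If $k$ is a rotation of the sphere or a translation of the torus, then $\Psi^\pm_{kx}(f)=\Psi^\pm_x(f\circ k)$. Since $f\circ k$ depends continuously on $k$, this gives continuity in $x$. We have $L\ll R^{(d^2+4d+2)/2}$, and the exponent is smaller than $2d^2$. So for large $R$ the averages $\Psi^\pm$ have complexity $R^{2d^2}$.

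Choosing $g=f$ shows that $\Psi_x^-(f)\le\nu_R(x,f)\le\Psi_x^+(f)$ for $f\in\CE_\lambda$. Lemma \ref{lemma:sandwich} now gives \eqref{eqn:squeeze}.

\subsection{Verification of \eqref{eqn:gap}}
Call $f$ \emph{stable at $x$} if $J(f)\ge2\alpha$ on $B(x,R+1)$. Suppose that this is the case. If $\|f-g\|_x\le\tau$, then \eqref{eqn:C2} allows us to apply Lemma \ref{lemma:stable} to $f$ and $g$. If $\|f-g\|_x>\tau$, then $g$ contributes at least $C_0$ to the infimum and at most $0$ to the supremum. Consequently
$$\frac{\CN_{R-1}(x,f)}{\lambda^dv(R)}\le\Psi_x^-(f)\le\Psi_x^+(f)\le\frac{\CN_{R+1}(x,f)}{\lambda^dv(R)}.$$
The difference of the outer terms is nonnegative for every $x$, stable or not. By Lemma \ref{lemma:sandwich} and \eqref{eqn:volume}, its integral over $\CM$ is
$$\frac{v(R+1)}{v(R)}\int\nu_{R+1}(x,f)\,dx-\frac{v(R-1)}{v(R)}\int\nu_{R-1}(x,f)\,dx\ll R^{-1/2}.$$
Therefore
$$\Psi^+(f)-\Psi^-(f)\ll R^{-1/2}+\int\mathbf 1_{\{f\text{ is not stable at }x\}}\,dx.$$
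Thus \eqref{eqn:gap} follows from the next claim, a quantitative form of Bulinskaya's lemma (compare \cite{NS1,NS2}).

\begin{claim}
For every $x$, the probability that $G$ is not stable at $x$ is $O(1/R)$.
\end{claim}

\begin{proof}
As $\E\|G\|_x^2=1$, we have $\|G\|_x\le\sqrt R$ outside an event of probability at most $1/R$. In that case \eqref{eqn:C2} shows that $J(G)$ is Lipschitz along curves in $B(x,R+2)$, with constant $\Lambda=C_1R^{(d+1)/2}$. If also $J(G)(y)<2\alpha$ for some $y\in B(x,R+1)$, then $J(G)<3\alpha$ on $B(y,\alpha/\Lambda)$. By \eqref{eqn:volume}, this ball occupies a fraction $\gg(\alpha/(\Lambda R))^d$ of $B(x,R+2)$.

On the other hand, \eqref{eqn:cov} shows that at any fixed point $z$ the $d+1$ coordinates of $(G,\nabla G)$ are independent gaussians, with variances $1$ or $1/d$. So $\P(J(G)(z)<3\alpha)\ll\alpha^{d+1}$. By Fubini's theorem and Markov's inequality, the probability in question is
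$$\ll R^{-1}+\alpha(\Lambda R)^d\ll R^{-1}+\alpha R^{d(d+3)/2}=2R^{-1}.\qedhere$$
\end{proof}

\section{Checking delocalization for an arbitrary basis}\label{section:deloc}

Fix $p=2+2/d$, so that $2<p\le3$.

\begin{lemma}\label{lemma:deloc}
Every orthonormal basis of $\CE_\lambda$ satisfies
$$n^{-p/2}\sum_{j=1}^n\int|\varphi_j|^p\,dx\ll n^{-1/d^2}.$$
\end{lemma}

\begin{proof}
It is enough to show that every $\varphi\in\CE_\lambda$ with $\|\varphi\|=1$ obeys
\begin{equation}\label{eqn:Lp}
\int|\varphi|^p\ll n^{1/d-1/d^2}.
\end{equation}
On the sphere, Sogge \cite{So} proved that $\|\varphi\|_{L^q}\ll_q\lambda^{\frac{d-1}2(\frac12-\frac1q)}$ for $2\le q\le2(d+1)/(d-1)$. With $q=p$ this gives $\int|\varphi|^p\ll n^{1/(2d)}$, which implies \eqref{eqn:Lp}.

On the torus, write $\varphi=\sum_\mu b_\mu e^{2\pi i\langle\mu,x\rangle}$. Let $M$ be the largest number of representations of a nonzero vector $w$ as $\mu-\mu'$, where $\mu,\mu'\in\Z^d$ and $|\mu|^2=|\mu'|^2=m$. By Parseval's identity and the Cauchy--Schwarz inequality,
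$$\int\varphi^4=\sum_w\Big|\sum_{\mu-\mu'=w}b_\mu\overline{b_{\mu'}}\Big|^2\le1+M.$$
H\"older's inequality gives $\int|\varphi|^p\le(\int\varphi^4)^{1/d}$. So it remains to prove that $M\ll n^{1-1/d}$.

For fixed $w\neq0$, the point $\mu$ lies in the hyperplane $2\langle\mu,w\rangle=|w|^2$. If $d=2$, then $M\le2$. If $d\ge3$, a hyperplane contains $O_\eta(m^{(d-3)/2+\eta})$ of the lattice points on the sphere, for every $\eta>0$. This is a standard consequence of the divisor bound; see \cite{BR}.

If $d=3$ and $4\mid m$, or if $d=4$ and $8\mid m$, all coordinates of all the $\mu$ are even. Replacing $m$ by $m/4$ then changes neither $M$ nor $n$. Once these cases are excluded, the classical estimates for sums of squares give $n\gg_\eta m^{(d-2)/2-\eta}$ whenever $n>0$ (see \cite{Gr}; for $d=3$ this uses Siegel's ineffective theorem). Since $(d-3)/(d-2)<1-1/d$, a small $\eta$ gives the required bound.
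\end{proof}

\section{Proof of Theorems \ref{theorem:main} and \ref{theorem:tails}}\label{section:main}

\subsection{Proof of Theorem \ref{theorem:main}}
Take $\Psi^\pm$ from Theorem \ref{theorem:approx}, and let $Q=R^{2d^2}$. Evaluating \eqref{eqn:squeeze} at $G$ and using \eqref{eqn:gap}, we find
$$\E\Psi^\pm(G)=a_\lambda+O(R^{-1/2}).$$
By Theorem \ref{theorem:local}, both inequalities $|\Psi^\pm(F)-\E\Psi^\pm(G)|\le1/Q$ hold outside an event of probability at most $4\exp(-cQ^{-B}n)$. When they hold, \eqref{eqn:Lip} and \eqref{eqn:squeeze} give
$$|\lambda^{-d}\CN(f)-a_\lambda|\le2/Q+O(R^{-1/2})\qquad\text{whenever }\|f-F\|\le Q^{-2}.$$
Choose $R=C\eps^{-2}$, with $C=C(d)$ so large that the right side is at most $\eps$. As $\eps\le1/2$, there is $A=A(d)$ with $\eps^A\le Q^{-B}\le Q^{-2}$. Finally, $\min(1,4e^{-s})\le2e^{-s/2}$ for $s\ge0$. \qed

\begin{remark}
Theorem \ref{theorem:main} remains true if both $\CN$ and $a_\lambda$ count only the domains whose homeomorphism type lies in a prescribed family. Indeed, Lemma \ref{lemma:sandwich} was proved one domain at a time, and the map in Lemma \ref{lemma:stable} is a diffeomorphism.
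\end{remark}

\subsection{Proof of Theorem \ref{theorem:tails}(i)}
Let $\delta=\eps^{2A}/16$, and choose $U$ so that $\kappa^2:=\E\,\xi^2\mathbf 1_{|\xi|>U}\le\delta/2$. Let $b$ and $s^2$ be the mean and the variance of $\xi\mathbf 1_{|\xi|\le U}$. Then $|b|\le\kappa$ and $s^2=1-\kappa^2-b^2\ge1/4$. The bounded variables $(\xi_j\mathbf 1_{|\xi_j|\le U}-b)/s$ satisfy Condition \ref{cond}. Let $F'$ be the corresponding eigenfunction. If $\sum_j\xi_j^2\mathbf 1_{|\xi_j|>U}\le\delta n$, then
$$\|F/s-F'\|\le2(\sqrt\delta+\kappa)\le\eps^A.$$
Since $\CN(F/s)=\CN(F)$, the inequality follows from Theorem \ref{theorem:main} applied to $F'$. Its last term tends to zero by the law of large numbers. \qed

\subsection{Proof of Theorem \ref{theorem:tails}(ii)}
We perturb an eigenfunction with few nodal domains, as was done in \cite{NS1} to show that Theorem \ref{theorem:NS} is sharp. Write $\varphi=\varphi_1$. Its nodal domains are caps or parallel bands, and $\CN(\varphi)\ll\lambda$.

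\begin{claim}
There is $\alpha_0=\alpha_0(d)>0$ such that $J(\varphi)\ge2\alpha_0$ everywhere, for all large $\lambda$.
\end{claim}

\begin{proof}
On the torus $J(\varphi)=\sqrt2$. On the sphere write $\varphi=Z(\theta)$, where $\theta\in[0,\pi]$ is the polar angle, so that
$$Z''+(d-1)\cot\theta\,Z'+\lambda^2Z=0.$$
The function $S=J(\varphi)^2=Z^2+\lambda^{-2}Z'^2$ has $S'=-2(d-1)\lambda^{-2}\cot\theta\,Z'^2$. It is therefore smallest at $\theta=\pi/2$.

The function $u=(\sin\theta)^{(d-1)/2}Z$ solves $u''+(\lambda^2+q)u=0$, where $|q|\ll(\sin\theta)^{-2}$. Hence $W=u^2+\lambda^{-2}u'^2$ satisfies $|W'|\le|q|W/\lambda$. The integral of $|q|/\lambda$ over $\{\sin\theta\ge1/\lambda\}$ is $O(1)$, so on this interval
$$u^2\le W\ll W(\pi/2)=S(\pi/2).$$
The two remaining caps have measure $O(\lambda^{-d})$, and $Z^2\le n\ll\lambda^{d-1}$ by \eqref{eqn:cov}. Thus $1=\|\varphi\|^2\ll S(\pi/2)+\lambda^{-1}$.
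\end{proof}

Let $h\in\CE_\lambda$. By \eqref{eqn:C2} and Lemma \ref{lemma:stable}, we have $\CN_R(x,\varphi+h)\le\CN_{R+1}(x,\varphi)$ unless $\|h\|_x>\alpha_0/(C_1R^{d/2})$. By \eqref{eqn:average}, the exceptional points $x$ have measure $O(R^d\|h\|^2)$. Lemma \ref{lemma:sandwich} then yields
$$\lambda^{-d}\CN(\varphi+h)\ll\lambda^{1-d}+R^d\|h\|^2+R^{-1/2}.$$
With probability at least $\frac12\P(|\xi|>T\sqrt n)$, both $|\xi_1|>T\sqrt n$ and $\sum_{j\ge2}\xi_j^2\le2n$. In that case $F$ is a nonzero multiple of some $\varphi+h$ with $\|h\|^2\le2/T^2$. It remains to choose first $R$ and then $T$ large in terms of $\eps$. \qed

\subsection{Proof of Corollary \ref{cor:iff}}
If $\xi$ is subgaussian, apply Theorem \ref{theorem:main} and recall that $a_\lambda\to a(d)$.

Conversely, assume the concentration estimate. As $a(d)>0$, Theorem \ref{theorem:tails}(ii) provides constants $T,C,c>0$ with $\P(|\xi|>T\sqrt n)\le Ce^{-cn}$ for all large dimensions $n$ of eigenspaces. The ratio of consecutive dimensions tends to one. Hence $\P(|\xi|>s)\le C'e^{-c's^2}$ for all $s>0$. \qed

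\section{Proof of Theorem \ref{theorem:local}}\label{section:general}

Throughout this section Condition \ref{cond} holds, and $\Psi$ is a local statistic of complexity $Q$.

\subsection{Universality of the mean}
We use Lindeberg's replacement method, after a projection to finitely many dimensions.

\begin{lemma}\label{lemma:mean}
We have
$$|\E\Psi(F)-\E\Psi(G)|\le\frac1{4Q}+O_K\big(Q^{3d+5}n^{-1/d^2}\big).$$
\end{lemma}

\begin{proof}
Set
$$\eta=\frac1{16Q^2},\qquad D=(8Q/\eta)^d,\qquad\sigma=\eta/\sqrt D,$$
and fix $x$. By \eqref{eqn:volume}, a maximal $\eta/2$-separated subset of $B(x,r)$ has at most $D$ points. So the ball can be partitioned into at most $D$ measurable sets of diameter at most $\eta$. Let $P$ be the orthogonal projection of $H_x$ onto the space $V$ of functions that are constant on each part.

By \eqref{eqn:cov} and integration along a geodesic, $\E|F(y)-F(z)|^2\le\operatorname{dist}(y,z)^2$. Hence $\E\|F-PF\|_x\le\eta$, and the same holds for $G$.

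For $u\in V$ put $\Phi(u)=\E\Psi_x(u+\sigma Y)$, where $Y$ is a standard gaussian vector in $V$. Then $|\Phi-\Psi_x|\le Q\sigma\sqrt D=Q\eta$ on $V$, and therefore
\begin{equation}\label{eqn:smooth}
|\E\Psi_x(F)-\E\Psi_x(G)|\le4Q\eta+|\E\Phi(PF)-\E\Phi(PG)|.
\end{equation}

Let $e\in V$ be a unit vector. Placing one derivative on the Lipschitz function $\Psi_x$ and the others on the gaussian density, we get $|\partial_e^2\Phi|\le Q/\sigma$ and $|\partial_e^3\Phi|\le2Q/\sigma^2$. So the second order Taylor polynomial of $\Phi$ at any $u$ approximates $\Phi(u+w)$ with error at most
$$Q\min\big(\sigma^{-1}\|w\|_x^2,\ \sigma^{-2}\|w\|_x^3\big)\le Q\sigma^{-2}\|w\|_x^p.$$
Take the $g_j$ independent of the $\xi_j$, and replace $\xi_j$ by $g_j$ for one index at a time. At each step, expand around the sum of the other $n-1$ terms. The two Taylor polynomials have the same expectation, because $\xi_j$ and $g_j$ share their first two moments. As $\E|\xi_j|^p\ll_K1$ and $\|P\varphi_j\|_x\le\|\varphi_j\|_x$, we obtain
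$$|\E\Phi(PF)-\E\Phi(PG)|\ll_KQ\sigma^{-2}n^{-p/2}\sum_j\|\varphi_j\|_x^p.$$
Here $\sigma^{-2}\ll Q^{3d+4}$. Insert this bound in \eqref{eqn:smooth}, integrate over $x$, and apply \eqref{eqn:average} and Lemma \ref{lemma:deloc}.
\end{proof}

\subsection{Concentration about the median}
We use the isoperimetric inequality for the Hamming distance \cite[Proposition 2.1.1]{Ta}. If $X$ has $n$ independent coordinates and $\P(X\in S)>0$, then the probability that $X$ differs from every point of $S$ in at least $k$ coordinates is at most $e^{-k^2/n}/\P(X\in S)$.

\begin{lemma}\label{lemma:median}
Let $m_0$ be a median of $\Psi(F)$. There are an absolute constant $C$ and $c=c(K)>0$ such that, for $0<t\le1$,
$$\P\big(|\Psi(F)-m_0|>Qt\big)\le C\exp(-ct^6n).$$
\end{lemma}

\begin{proof}
Let $X=(\xi_1,\dots,\xi_n)$ and $\delta=c_1t^3$. Here $c_1=c_1(K)<1$ is chosen so that $\delta\log(2e/\delta)\le t^2/(8K^2)$ for all $0<t\le1$. Define
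$$\Omega=\Big\{z\in\R^n:\ \sum_{j\in I}z_j^2\le t^2n/4\ \text{ whenever }|I|\le\delta n\Big\}.$$
There are at most $(e/\delta)^{\delta n}$ such sets $I$. Condition \ref{cond} and Markov's inequality give
$$\P(X\notin\Omega)\le(2e/\delta)^{\delta n}e^{-t^2n/(4K^2)}\le e^{-t^2n/(8K^2)}.$$
We may assume that the right side is at most $1/4$, since otherwise the lemma is trivial.

Let $S$ be the set of $z\in\Omega$ with $\Psi(n^{-1/2}\sum_jz_j\varphi_j)\le m_0$. Then $\P(X\in S)\ge1/4$. Outside an event of probability at most $4e^{-\delta^2n}+e^{-t^2n/(8K^2)}$, the vector $X$ lies in $\Omega$ and differs from some $z\in S$ in fewer than $\delta n$ coordinates. As both vectors lie in $\Omega$, their Euclidean distance is at most $t\sqrt n$. By \eqref{eqn:Lip}, we get $\Psi(F)\le m_0+Qt$. The lower tail is treated in the same way.
\end{proof}

\subsection{Conclusion}
Let $C_2=C_2(d,K)$ be large. If $n<C_2Q^B$, Theorem \ref{theorem:local} holds trivially with $c\le(\log2)/C_2$. So assume $n\ge C_2Q^B$. Since $B=d^2(3d+6)$, Lemma \ref{lemma:mean} gives
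$$|\E\Psi(F)-\E\Psi(G)|\le\frac1{2Q}.$$
Lemma \ref{lemma:median} with $t=1/(8Q^2)$ gives
$$q:=\P\Big(|\Psi(F)-m_0|>\frac1{8Q}\Big)\le C\exp(-c'Q^{-12}n).$$
Because $B\ge13$ and $C_2$ is large, we have both $q\le1/(8Q^2)$ and $q\le\exp(-Q^{-B}n)$. The first bound, together with $0\le\Psi\le Q$, shows that
$$|\E\Psi(F)-m_0|\le\frac1{8Q}+Qq\le\frac1{4Q}.$$
Thus, with probability at least $1-\exp(-Q^{-B}n)$,
$$|\Psi(F)-\E\Psi(G)|\le\frac1{8Q}+\frac1{4Q}+\frac1{2Q}<\frac1Q.$$
This proves Theorem \ref{theorem:local}. \qed

\end{document}
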